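# Smooth free boundaries for singular and impulse control in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1989 Soner and Shreve proved that the convex singular control problem for planar Brownian motion has a $C^2$ value function and a regular free boundary. We prove this in every dimension, for smooth data, nonlinear drift and any smooth, uniformly convex gradient constraint. The value function is $C^{2,1}$ but not $C^3$, the free boundary is $C^\infty$ with no singular points, and the optimal process is an obliquely reflected diffusion. We then treat the impulse control problem obtained by adding a small fixed cost $c$. An exactly optimal strategy waits until the state reaches one smooth hypersurface and then moves it to a second one. Both surfaces and the value are determined to leading order in $c$.

## 1. Introduction

### 1.1 The problem

Liu and Zervos [LZ] solve a harvesting problem for a one-dimensional diffusion with a fixed cost $c$ per intervention. In their principal case the optimal rule is a *$\beta$-$\gamma$ strategy*: wait until the state reaches $\beta$, then move it to $\gamma$. The two levels merge as $c\downarrow0$. We prove a counterpart for any number of interacting state variables. The main obstacle is the regularity of the limiting problem $c=0$.

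Let $n\ge2$ and
$$dX_t=b(X_t)\,dt+\sqrt2\,dW_t-d\zeta_t,\qquad X_{0-}=x\in\mathbb R^n,\qquad \mathcal L=\Delta+b\cdot\nabla .$$
Let $\ell(\xi)=\max_{p\in K}p\cdot\xi$ for a convex body $K$. For $c\ge0$ put
$$u_c(x)=\inf_\zeta\ \mathbb E\Big[\int_0^\infty e^{-rt}h(X_t)\,dt+\int_{[0,\infty)}e^{-rt}\ell(d\zeta_t)+c\sum_{t\ge0}e^{-rt}\mathbf 1_{\{\Delta\zeta_t\ne0\}}\Big].$$
Controls are adapted, càdlàg and of locally finite variation. When $c>0$ they are piecewise constant. Write
$$\Theta_p(x)=h(x)+p\cdot b(x)-r\,p\cdot x .$$
Our global results use the following assumptions.

* **(A1)** $K=\{H\le0\}$ is compact, where $H\in C^\infty(\mathbb R^n)$, $D^2H>0$ and $H(0)<0$.
* **(A2)** $b$ and $h\ge0$ are smooth, and $Db$, $D^2b$, $D^2h$ are bounded. For some $\Lambda\in[0,r/2)$ we have $e\cdot Db\,e\le\Lambda|e|^2$ for all $e$.
* **(A3)** There is $\kappa>0$ with $D^2\Theta_p\ge\kappa I$ for all $p\in K$.

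In harvesting terms, negative components of $d\zeta$ represent restocking. A sales revenue $k\cdot d\zeta$ is absorbed by Itô's formula, which replaces $h$ by $h-k\cdot b+rk\cdot x$. Thus (A3) corresponds to the concavity of the function $\Theta$ in the examples of [LZ].

The dynamic programming equation for $u=u_0$ is
$$\max\{ru-\mathcal Lu-h,\ H(\nabla u)\}=0. \tag{1.1}$$
For $c>0$ it is
$$\max\{ru_c-\mathcal Lu_c-h,\ u_c-Mu_c\}=0,\qquad Mu_c(x)=c+\min_y\,[u_c(y)+\ell(x-y)]. \tag{1.2}$$

### 1.2 Previous results

*Singular control.* The general theory gives $C^{1,1}$ solutions of (1.1) [Ev, Wi, Hy]. For $b=0$, $K$ a ball and $n=2$, Soner and Shreve [SS1] proved that $u$ and the free boundary are $C^{2,\alpha}$, and constructed the optimal reflected process.

In higher dimensions, second-order smooth fit or free boundary regularity is known for radial data [DZ, Hy], for control in a single direction [SS2], and for polyhedral constraints away from corners [WCM, CQ]. In the last two settings the direction of control is locally constant. Kruk [Kr] and Dianetti and Ferrari [DF] characterise optimal controls through a modified Skorokhod problem. That formulation allows jumps along the boundary and bypasses its regularity. To my knowledge, the Soner–Shreve theorem has remained open for $n\ge3$, even when $b=0$ and $K$ is a ball.

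*Impulse control.* The one-dimensional theory is extensive [AL, Eg, LZ] and includes the limit $c\downarrow0$ [Ø, HSZ]. In several dimensions there are regularity results for the value function [CF, GW]. For purely fixed costs there are also partial results on the free boundary [Ja] and asymptotically optimal policies [AMS]. I know of no theorem giving smooth trigger and target surfaces for a general class of multidimensional problems with fixed and proportional costs.

### 1.3 New results

For a solution $u$ of (1.1), write $\Omega=\{H(\nabla u)<0\}$ and $N=\nabla H(\nabla u)$. The first theorem is local and does not assume (A1)–(A3).

**Theorem A.** *Let $O\subset\mathbb R^n$ be open and convex, $r\in\mathbb R$ and $b,h\in C^\infty(O)$. Let $H$ be smooth with $D^2H>0$ and $\inf H<0$. Suppose that $u\in C^{1,1}_{\rm loc}(O)$ is convex, solves (1.1) almost everywhere, and satisfies*
$$D^2h+\textstyle\sum_k\partial_ku\,D^2b_k>0\quad\text{in }O. \tag{1.3}$$
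*Then the following hold near every point of $\Sigma=O\cap\partial\Omega$.*

1. *$\Sigma$ is a $C^\infty$ hypersurface with $\Omega$ on one side. The field $N$ is transversal to $\Sigma$ and points out of $\Omega$.*
2. *$u$ is $C^{2,1}$, and it is $C^\infty$ up to $\Sigma$ from each side.*
3. *On $\Sigma$ we have $\ker D^2u=\mathbb RN$. The quantity $a=-D^3u[N,N,N]$, computed from $\Omega$, is strictly positive. Computed from the other side it is zero, so $u$ is not $C^3$.*

Taking $r=0$, this also covers Hynd's solution of the ergodic problem [Hy] whenever the running cost has positive definite Hessian.

**Theorem B.** *Assume (A1)–(A3). Then Theorem A applies to $u=u_0$ on $\mathbb R^n$, and $u\in C^{2,1}_{\rm loc}(\mathbb R^n)$. The set $\Omega$ is a bounded smooth domain. The maps*
$$\nabla u:\Sigma\to\partial K,\qquad \Sigma\times[0,\infty)\ni(z,t)\mapsto z+tN(z)\in\mathbb R^n\setminus\Omega$$
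*are diffeomorphisms. It is optimal to move an initial state $z+tN(z)$ to $z$, and then to reflect the process in $\overline\Omega$ in the direction $-N$.*

Put $\rho=(3/(2a))^{1/3}$ on $\Sigma$. Let $v\in C^\infty(\overline\Omega)$ be the solution of
$$\mathcal Lv=rv\ \text{ in }\Omega,\qquad N\cdot\nabla v=\tfrac12a\rho^2\ \text{ on }\Sigma. \tag{1.4}$$

**Theorem C.** *Assume (A1)–(A3). For every sufficiently small $c>0$ there are smooth functions*
$$\beta_c=\rho\,c^{1/3}+O(c^{1/2}),\qquad \gamma_c=-\rho\,c^{1/3}+O(c^{2/3})$$
*on $\Sigma$ such that $\Sigma_c^+=\{z+\beta_c(z)N(z)\}$ and $\Sigma_c^-=\{z+\gamma_c(z)N(z)\}$ have the following properties.*

1. *The waiting region $\{u_c<Mu_c\}$ is exactly the bounded domain enclosed by $\Sigma_c^+$.*
2. *For $x$ outside the waiting region, the minimum in $Mu_c(x)$ is attained at a unique point $y_c(x)\in\Sigma_c^-$. The map $y_c$ is smooth and restricts to a diffeomorphism $\Sigma_c^+\to\Sigma_c^-$.*
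3. *It is optimal to jump from $x$ to $y_c(x)$ whenever $x$ is outside the waiting region, and otherwise to do nothing.*
4. *$u_c=u+c^{2/3}v+O(c^{4/3})$ uniformly on $\overline\Omega$.*

The results do not cover state-dependent volatility, constraints with corners, or large $c$.

### 1.4 Method

Following [SS1], we view $w=-H(\nabla u)$ as the solution of an obstacle problem. Its right-hand side involves $D^2u$, so it is not known in advance to be continuous or positive.

The new observation is that $\Delta^2w$ is bounded above. This yields $\Delta\sqrt w\ge-C$, by a computation modelled on the Aronson–Bénilan estimate for the porous medium equation [AB]. Consequently $\sqrt w$ is a lower barrier for $D^2u$, and this excludes degenerate and singular boundary points.

## 2. Standard results used

Throughout, $C$ and $\delta$ denote large and small positive constants that may change from line to line.

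**(T1) Elliptic theory.** We use the Harnack, $W^{2,p}$ and Schauder estimates of [GT], including the $C^{1,\alpha}$ boundary estimates (§8.11) and the oblique derivative problem (§6.7). We also use two further facts.

* A $C^2$ solution of an elliptic equation $\mathcal F(y,\varphi,D\varphi,D^2\varphi)=0$ with $\mathcal F\in C^{k,\alpha}$, $k\ge1$, is $C^{k+2,\alpha}$ [GT, Lemma 17.16].
* If $u\in C^{1,1}$ and $|\Delta u(x)-\lambda|\le C|x-z|^\alpha$ a.e., with $0<\alpha<1$, then there is a quadratic polynomial $P$ with $\Delta P=\lambda$ and $|u-P|\le C'|x-z|^{2+\alpha}$ [CC, Ch. 8].

**(T2) The obstacle problem.** Let $w\ge0$ belong to $W^{2,p}_{\rm loc}$ for all $p<\infty$ and solve $\Delta w=f\mathbf 1_{\{w>0\}}$, with $f>0$ Hölder continuous.

* Where $\{w>0\}$ is a Lipschitz subgraph, its boundary is $C^{1,\alpha}$ for some $\alpha>0$ [Ca, FGS].
* If the boundary is $C^{k,\alpha}$, $k\ge1$, and $f$ is $C^{k,\alpha}$ up to it, then the boundary is $C^{k+1,\alpha}$ [KN].

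Also, a continuous viscosity solution of $\min\{g,\ m-(\mathcal L-r)g\}=0$ with $m$ smooth lies in $W^{2,p}_{\rm loc}$ for all $p<\infty$. It satisfies $(\mathcal L-r)g=m\mathbf 1_{\{g>0\}}$ a.e.

**(T3) Dynamic programming.** The functions $u_0$ and $u_c$ are continuous viscosity solutions of (1.1) and (1.2) [FS, Ch. VIII; ØS].

**(T4) Reflection.** In a bounded smooth domain, an SDE with Lipschitz coefficients and a smooth, strictly inward reflection field has a unique strong solution [LS, DI].

## 3. Proof of Theorem A

### 3.1 The key estimate

**Lemma 1.** *Let $w\ge0$ be continuous on $\overline{B_R}$ and smooth in $\omega=B_R\cap\{w>0\}$. Suppose that in $\omega$*
$$|\nabla w|^2\le Cw,\qquad|\Delta w|\le C,\qquad\Delta^2w\le C.$$
*Then $s=\sqrt{2w}$ satisfies $\Delta s\ge-C'$ in $\omega\cap B_{R/2}$.*

*Proof.* Put $y=\Delta s$. Both $s$ and $\nabla s$ are bounded, and $sy+|\nabla s|^2=\Delta w$. Hence $y\ge-C/s$. Let $L=s\Delta+4\nabla s\cdot\nabla$. Applying $\Delta$ to the last identity gives
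$$Ly=\Delta^2w-y^2-2|D^2s|^2\le C-(1+2/n)y^2 .$$
Let $k=1+1/n$. Then
$$Ls^{-k}=-k\,y\,s^{-k}+k(k-3)s^{-k-1}|\nabla s|^2\le-k\,y\,s^{-k}.$$
Let $\Psi=\lambda(R^2-|x|^2)^{-2}$. We have $|L\Psi|\le C\Psi^2/\lambda$, so we may fix $\lambda$ with $|L\Psi|\le\Psi^2/(2n)$.

For $\epsilon>0$, the function $y+\epsilon s^{-k}+\Psi$ tends to $+\infty$ at $\partial\omega$, because $k>1$. It therefore attains its minimum in $\omega$. If this minimum is negative, then at the minimum point $y<0$, $\epsilon s^{-k}<|y|$ and $\Psi<|y|$. At that point
$$0\le L(y+\epsilon s^{-k}+\Psi)\le C-\Big(1+\frac2n\Big)y^2+ky^2+\frac{y^2}{2n}=C-\frac{y^2}{2n}.$$
So the minimum is at least $-\sqrt{2nC}$. Let $\epsilon\downarrow0$. ∎

### 3.2 The proof

Fix $x_0\in\Sigma$. We work in a ball centred at $x_0$, which we shrink finitely many times. Since $H$ is convex and takes negative values, $N(x_0)\ne0$. Put
$$A=D^2u,\quad G=D^2H(\nabla u),\quad w=-H(\nabla u),\quad s=\sqrt{2w},$$
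$$F=ru-b\cdot\nabla u-h,\qquad \mu=\Delta u-F .$$
The functions $N,w,F$ are Lipschitz, with $DN=GA$ and $\nabla w=-AN$. The function $\mu$ is bounded and nonnegative. It vanishes in $\Omega$, where $u$ is therefore smooth. Define
$$\mathfrak f(x,p,A)=\nabla H(p)\cdot\big(\nabla\Theta_p(x)+Ab(x)\big)-\operatorname{tr}\big(A\,D^2H(p)\,A\big),$$
and set $f=\mathfrak f(x,\nabla u,A)=-N\cdot\nabla F-\operatorname{tr}(AGA)$.

**Step 1: rays.** Let $x\notin\Omega$ and $p=\nabla u(x)$. By convexity of $H$, every $q$ with $H(q)\le0$ satisfies $q\cdot N(x)\le p\cdot N(x)$. Hence $u(x+tN(x))\le u(x)+t\,p\cdot N(x)$ for $t\ge0$. The supporting plane of $u$ at $x$ therefore touches $u$ along this ray, so
$$\nabla u(x+tN(x))=\nabla u(x)\qquad(x\notin\Omega,\ t\ge0). \tag{3.1}$$

**Step 2: $\Delta w$ is bounded.** For small $t>0$ the map $T_t=\mathrm{id}+tN$ is bi-Lipschitz. Lipschitz maps that agree on a set have the same derivative a.e. on it. So (3.1) gives $(A\circ T_t)(I+tGA)=A$ a.e. outside $\Omega$, and $|\mu\circ T_t-\mu|\le Ct$ there. In $\Omega$ we have $\mu\circ T_t\ge0=\mu$. Thus $\mu\circ T_t\ge\mu-Ct$ a.e.

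For a test function $\phi\ge0$, a change of variables gives
$$\int\mu\phi\ \ge\int(\mu-Ct)\,(\phi\circ T_t)\det DT_t=\int\mu\phi+t\int\big(\mu\operatorname{div}(\phi N)-C\phi\big)+O(t^2).$$
Hence the distribution $N\cdot\nabla\mu:=\operatorname{div}(\mu N)-\mu\operatorname{div}N$ is at least $-C$.

For smooth $u$ one has
$$\Delta H(\nabla u)=\operatorname{tr}(AGA)+\operatorname{div}(N\Delta u)-\Delta u\operatorname{div}N.$$
This identity extends to $u\in C^{1,1}$ by mollification. Therefore $\Delta w=f-N\cdot\nabla\mu\le C$.

Conversely, $w\ge0$ and $\Delta w=f\ge-C$ on $\{w>0\}$. So $w+C|x|^2$ has the local sub-mean value property at every point, and $\Delta w\ge-C$. It follows that $w\in W^{2,p}$ for all $p<\infty$, and
$$\Delta w=f\mathbf 1_\Omega,\qquad N\cdot\nabla\mu\in L^\infty,\qquad|\nabla w|^2\le Cw. \tag{3.2}$$
The last bound comes from the Harnack inequality and the gradient estimate on the ball of radius $\sqrt{w(x)}$ about $x$.

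**Step 3: $\Delta^2w\le C$ in $\Omega$.** In $\Omega$ we have $\Delta\nabla u=\nabla F=O(1)$ and $\Delta A=D^2F=O(1+|\nabla A|)$. The function $\mathfrak f$ is smooth and quadratic in $A$, and $A$ is bounded. The chain rule gives
$$\Delta^2w=\Delta f=-2\sum_k\operatorname{tr}(\partial_kA\,G\,\partial_kA)+O(1+|\nabla A|)\le-\delta|\nabla A|^2+C(1+|\nabla A|)\le C.$$
By Lemma 1,
$$\Delta s\ge-C,\qquad|\nabla s|\le C\qquad\text{in }\Omega. \tag{3.3}$$

**Step 4: a lower bound for the Hessian.** We claim that for some $\eta>0$
$$A\ge\eta\,s\,I\qquad\text{in $\Omega$ near }x_0. \tag{3.4}$$
Let (3.3) hold in $B_{2R}(x_0)$, and suppose that (3.4) fails at $x_1\in\Omega\cap B_R(x_0)$. Consider
$$u_{ee}(x)-\eta s(x)+\eta R^{-2}\|s\|_\infty|x-x_1|^2,\qquad x\in\Omega\cap B_R(x_1),\ |e|=1 .$$
This function takes a negative value. Since $u_{ee}\ge0$, its lower limit is nonnegative as $x$ approaches $\Sigma$ or $\partial B_R(x_1)$. So it has a negative interior minimum.

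At the minimum, $e$ is an eigenvector: $Ae=\lambda e$ with $0\le\lambda\le C\eta$. By (3.3), we also have $|\nabla u_{ee}|\le C\eta$ and $\Delta u_{ee}\ge-C\eta$ there. On the other hand, differentiating the equation twice and using (1.3) gives
$$\Delta u_{ee}=ru_{ee}-b\cdot\nabla u_{ee}-2\,\partial_eb\cdot Ae-(h_{ee}+b_{ee}\cdot\nabla u)\le C\eta-\delta .$$
This is a contradiction for small $\eta$.

**Step 5: $\Sigma$ is Lipschitz and $f$ is positive.** By (3.4),
$$-N\cdot\nabla s=\frac{N\cdot AN}{s}\ge\eta|N|^2\quad\text{in }\Omega.$$
Choose coordinates so that $x_0=0$ and $N(0)$ is a positive multiple of $e_n$. Since $\nabla s$ is bounded, $\partial_es\le-\delta$ in $\Omega$ near $0$, for all unit vectors $e$ near $e_n$. For these $e$ and small $t>0$, it follows that
$$s(x-te)\ge\delta t\qquad(x\in\overline\Omega). \tag{3.5}$$
This cone condition shows that locally $\Omega=\{x_n<\psi(x')\}$ with $\psi$ Lipschitz. Moreover, near $0$ in $\Omega$,
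$$f=s\Delta s+|\nabla s|^2\ge-Cs+\delta^2\ge\delta^2/2 . \tag{3.6}$$

**Step 6: $u\in C^{2,\alpha}$ for $0<\alpha<1$.** Let $\Phi_t$ be the flow of $N$. Near $0$, the Lipschitz function $x_n-\psi(x')$ increases along the flow at a rate bounded below. So the backward trajectory from $x\notin\Omega$ crosses $\Sigma$ into $\Omega$ at a time $t(x)\le C\operatorname{dist}(x,\Omega)$ and at a point $\pi(x)$. Both $t$ and $\pi$ are Lipschitz. By (3.1),
$$\pi(x)=x-t(x)N(x),\qquad\nabla u(x)=\nabla u(\pi(x)). \tag{3.7}$$

Since $N$ is Lipschitz, the bound $N\cdot\nabla\mu\in L^\infty$ can be integrated along the flow (mollify and use Friedrichs' commutator lemma). This gives $|\mu-\mu\circ\Phi_{-t}|\le Ct$ a.e., for every rational $t>0$. Hence
$$0\le\mu\le C\operatorname{dist}(\cdot,\Omega)\quad\text{a.e.}$$

Thus $|\Delta u(x)-F(z)|\le C|x-z|$ for every $z\in\Sigma$. By (T1) and the gradient estimate, there are quadratic polynomials $P_z$ with
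$$|u-P_z|+|x-z|\,|\nabla u-\nabla P_z|\le C|x-z|^{2+\alpha},$$
uniformly in $z$. So $\nabla u$ is differentiable at $z$, with $A(z)=D^2P_z$. Comparing two such polynomials gives $|A(z)-A(z')|\le C|z-z'|^\alpha$.

For $x\in\Omega$, let $z$ be a nearest point of $\Sigma$ and let $d=|x-z|$. The interior Schauder estimate for $u-P_z$ on $B_d(x)$ gives $|A(x)-A(z)|\le Cd^\alpha$ and $[A]_{C^\alpha(B_{d/2}(x))}\le C$. Together these bounds give $A\in C^\alpha(\overline\Omega)$. Also $AN=-\nabla w=0$ on $\Sigma$.

Now differentiate (3.7) at almost every exterior point. With $A_0=A(\pi(x))$,
$$A=A_0(I-N\otimes\nabla t-tGA)=A_0-tA_0GA.$$
The eigenvalues of $A_0G$ are nonnegative, so
$$A=(I+tA_0G)^{-1}A_0. \tag{3.8}$$
The right side is $C^\alpha$ and equals $A_0$ on $\Sigma$. Therefore $u\in C^{2,\alpha}$ near $0$.

Consequently $f$ is Hölder continuous. By (3.2), (3.6) and (T2), $\Sigma$ is $C^{1,\alpha}$ for some $\alpha$, which we now fix.

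**Step 7: higher regularity.** Fix a small $d>0$ and put $\varphi(y)=u(y,d)$ for $y$ near $0\in\mathbb R^{n-1}$. The points $(y,d)$ lie outside $\overline\Omega$.

The equation $H(\nabla u)=0$ determines $p(y)=\nabla u(y,d)$ as a smooth function of $D\varphi$. The matrix $A_1(y)=A(y,d)$ is the symmetric matrix with tangential block $D^2\varphi$ that annihilates $\nabla H(p)$. It is therefore a smooth function of $(D\varphi,D^2\varphi)$.

For $d$ small, the characteristics $\Xi(y,t)=(y,d)-t\nabla H(p(y))$ cover a neighbourhood of $0$ diffeomorphically. They define a solution $U$ of $H(\nabla U)=0$ that equals $u$ outside $\Omega$ and satisfies
$$\nabla U\circ\Xi=p,\qquad D^2U\circ\Xi=(I-tA_1G)^{-1}A_1 .$$
In these coordinates $\Sigma$ is a graph $t=\vartheta(y)$.

Since $u\in C^2$, we have $rU-\mathcal LU=h$ on $\Sigma$. This is an equation in $n-1$ variables,
$$\mathcal F(y,\vartheta(y),\varphi,D\varphi,D^2\varphi)=0, \tag{3.9}$$
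with $\mathcal F$ smooth. At $y=0$ we have $A_1=\operatorname{diag}(D^2\varphi,0)$. The derivative of $\operatorname{tr}[(I-tA_1G)^{-1}A_1]$ with respect to $D^2\varphi$ is thus $I+O(d)$ there. So (3.9) is elliptic near $y=0$.

We prove by induction on $k\ge1$ that, locally,
$$\Sigma\in C^{k,\alpha},\qquad\varphi\in C^{k+1,\alpha},\qquad u\in C^{k+1,\alpha}(\overline\Omega).$$
Step 6 gives the case $k=1$. Assume the statement for $k$.

* The map $\Xi$ is $C^{k,\alpha}$, and hence so is $\vartheta$. By (3.9) and (T1), $\varphi\in C^{k+2,\alpha}$. Then $\nabla U=p\circ\Xi^{-1}$ shows that $U\in C^{k+2,\alpha}$.
* Each $u_{ij}$ is continuous on $\overline\Omega$ and equals $U_{ij}\in C^{k,\alpha}$ on $\Sigma$. It solves $\Delta u_{ij}=\partial_i(\partial_jF)$ with $\partial_jF\in C^{k-1,\alpha}(\overline\Omega)$. Boundary Schauder theory gives $u\in C^{k+2,\alpha}(\overline\Omega)$.
* Hence $f\in C^{k,\alpha}(\overline\Omega)$, and (T2) gives $\Sigma\in C^{k+1,\alpha}$.

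So $\Sigma$ is smooth, and $u$ is $C^2$ and smooth up to $\Sigma$ from each side. This proves parts 1 and 2.

**Step 8: part 3.** Let $z\in\Sigma$ and $N=N(z)$. By (3.4) and (3.5), every unit vector $e\in\ker A(z)$ satisfies $u_{ee}(z-tN)\ge\delta t$ for small $t>0$. Hence $D^3u(z)[e,e,N]<0$ from the inside. By (3.8), the same quantity vanishes from the outside. Taking $e$ parallel to $N$ proves the assertions about $a$.

If $e$ is tangent to $\Sigma$, then $D^3u[e,e,N]$ is a tangential derivative of the continuous function $D^2u[e,N]$. It therefore has the same value from both sides. So $\ker A(z)$ contains no nonzero tangent vector, and $\ker A(z)=\mathbb RN$. ∎

## 4. Proof of Theorem B

Assume (A1)–(A3). Since $r>2\Lambda$, the control $\zeta=0$ has finite cost. Taking $p=0$ in (A3) gives $h\ge\delta|x|^2-C$.

**Lemma 2.** *Let $c\ge0$ and let $Z$ be Lipschitz on $\mathbb R^n$. Suppose that $(r-\mathcal L)Z\le h$ in distributions, and that $Z(x)\le Z(y)+\ell(x-y)+c$ for all $x,y$. Then $Z\le u_c$.*

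*Proof.* Mollify $Z$ with an even kernel. This preserves the second inequality. It preserves the first up to a uniformly small error, because $Db$ and $D^2h$ are bounded. Apply Itô's formula along a control of finite cost. For such a control $\mathbb E\int_0^\infty e^{-rt}|X_t|^2dt<\infty$, so the terminal term tends to zero along a sequence of times. ∎

**Growth.** An initial jump shows that $u(x)\le u(y)+\ell(x-y)$. Lemma 2 applies to $Z=p\cdot x-C$, uniformly in $p\in K$. Hence $|u-\ell|\le C$.

**$C^{1,1}$ regularity.** Let $X$ be a controlled trajectory from $x$, and solve $\dot e_t=Db(X_t)e_t$ with $e_0=e$. Then $|e_t|\le e^{\Lambda t}|e|$. The processes $X\pm e_t$ are controlled trajectories from $x\pm e$, with controls
$$d\zeta^\pm=d\zeta+\big[b(X\pm e_t)-b(X)\mp Db(X)e_t\big]dt=d\zeta+O(|e_t|^2)\,dt.$$
Comparing costs gives $u(x+e)+u(x-e)-2u(x)\le C|e|^2$.

By (T3), $\Delta u$ is locally bounded below in the viscosity sense, and hence in distributions. Together with $D^2u\le CI$, this gives $u\in C^{1,1}_{\rm loc}$. So (1.1) holds a.e., and $u$ is smooth in $\Omega$.

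**Convexity.** We use Korevaar's method [Ko], as in [Hy]. For $0<\theta<1$, the function
$$\mathcal C(x,y)=2\theta u\big(\tfrac{x+y}2\big)-u(x)-u(y)$$
attains its maximum, because $|u-\ell|\le C$. Let $(x,y)$ be a maximum point and $z$ its midpoint. Then
$$p:=\nabla u(x)=\nabla u(y)=\theta\nabla u(z)\in\operatorname{int}K,$$
so $x,y\in\Omega$. Up to a constant, the smooth function $e\mapsto u(x+e)+u(y+e)$ touches $2\theta u(z+e)$ from above at $e=0$. The subsolution inequality at $z$ and the equation at $x$ and $y$ give
$$r\,\mathcal C(x,y)\le2\Theta_p(z)-\Theta_p(x)-\Theta_p(y)-2(1-\theta)h(z)\le0 .$$
Letting $\theta\uparrow1$ shows that $u$ is convex. Theorem A therefore applies.

**Geometry.** In $\Omega$ we have $h=ru-\Delta u-b\cdot\nabla u\le C(1+|x|)$, so $\Omega$ is bounded. For $p\in\operatorname{int}K$ the function $u-p\cdot x$ is coercive. Hence $\nabla u(\Omega)=\operatorname{int}K$ and $\nabla u(\Sigma)=\partial K$. By Theorem A, $\nabla u:\Sigma\to\partial K$ is a local diffeomorphism.

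Suppose $\nabla u(z)=\nabla u(z')$ for distinct $z,z'\in\Sigma$. Then $\nabla u$ is constant on $[z,z']$, so $z'-z\in\ker A(z)$. After relabelling, $z'=z+tN(z)$ with $t>0$. Transversality at $z'$ then puts part of the segment in $\Omega$, which is impossible. So $\nabla u|_\Sigma$ is a diffeomorphism. In particular $\Sigma$ is connected, and $\Omega$ is the bounded component of its complement.

Since $0\le D^2u\le CI$, we obtain
$$(z-z')\cdot(\nabla u(z)-\nabla u(z'))\ge C^{-1}|\nabla u(z)-\nabla u(z')|^2\ge\delta|z-z'|^2\quad(z,z'\in\Sigma). \tag{4.1}$$

The next lemma describes the exterior of $\Omega$ in a form that is stable under perturbation. *Cauchy data* consist of a smooth closed hypersurface $S$ and smooth maps $\varphi:S\to\mathbb R$ and $p:S\to\partial K$ with $d\varphi=p\cdot dy$. They are *$\delta$-close* to $(\Sigma,u,\nabla u)$ if some diffeomorphism $\iota:\Sigma\to S$ satisfies
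$$\|\iota-\mathrm{id}\|_{C^1}+\|p\circ\iota-\nabla u\|_{C^1}\le\delta.$$

**Lemma 3.** *There are $\delta_0,t_0,f_0>0$ such that the following hold for all $\delta_0$-close Cauchy data.*

(a) *The map $\Xi(y,t)=y+t\nabla H(p(y))$ is a diffeomorphism of $S\times(-t_0,\infty)$ onto its image. It is uniformly bi-Lipschitz on bounded sets, and it maps $S\times(0,\infty)$ onto the exterior of $S$.*

(b) *The function $E$ defined by $E\circ\Xi=\varphi+t\,\ell(\nabla H(p))$ is smooth, and*
$$\nabla E\circ\Xi=p,\qquad D^2E\circ\Xi=(I+tA_0G)^{-1}A_0 .$$
*Here $G=D^2H(p)$, and $A_0$ is the matrix that equals $dp$ on $T_yS$ and annihilates $\nabla H(p)$.*

(c) *The function $m_E=\mathcal LE-rE+h$ satisfies $\partial_t(m_E\circ\Xi)=\mathfrak f(\Xi,p,D^2E)$. For $t\ge0$ this rate is at least $f_0$.*

*Proof.* The matrix $A_0$ is symmetric, because $p\cdot dy$ is closed and $\nabla H(p)\cdot dp=0$. It is positive on $T_yS$ by closeness and Theorem A, so $A_0\ge0$. The differential
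$$d\Xi(\xi,\sigma)=(I+tGA_0)(\xi+\sigma\nabla H(p))$$
is therefore invertible for $t>-t_0$, if $t_0$ is small.

Inequality (4.1) persists under $C^1$-small perturbations. Suppose $\Xi(y,t)=\Xi(y',t')$, and write $p,p'$ for the corresponding values of $p$. Since $0\le\nabla H(p)\cdot(p-p')\le C|p-p'|^2$ on $\partial K$,
$$\delta|y-y'|^2\le(y-y')\cdot(p-p')=-t\nabla H(p)\cdot(p-p')-t'\nabla H(p')\cdot(p'-p)\le Ct_0|y-y'|^2 .$$
So $\Xi$ is injective for small $t_0$. The forward rays tend to infinity without meeting $S$ again. Their union is thus open and closed in the exterior of $S$. The uniform bounds follow from closeness to the unperturbed map. This proves (a).

Part (b) is the method of characteristics, together with $\ell(\nabla H(p))=p\cdot\nabla H(p)$.

For (c), note that along a ray $m_E=\operatorname{tr}A+\Theta_p+\text{const}$, where $A=D^2E$. We have $\dot A=-AGA$ and $A\nabla H(p)=0$, which give the stated rate. Also $\ddot A=2AGAGA\ge0$ and $\Theta_p$ is convex, so the rate is nondecreasing. At $t=0$ it is uniformly close to $f|_\Sigma$, which is positive by (3.6). ∎

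Apply Lemma 3 to $(\Sigma,u,\nabla u)$ and call the resulting function $U$. By (3.1), $U=u$ outside $\Omega$. This gives the second diffeomorphism in Theorem B, and shows that $u\in C^{2,1}_{\rm loc}(\mathbb R^n)$.

By (T4), there is a process in $\overline\Omega$ with $d\zeta=N(X)\,dL$, where $L$ is continuous and increases only on $\Sigma$. On $\Sigma$ we have $\nabla u\cdot N=\ell(N)$, so Itô's formula shows that its cost is $u$. Finally, $u(z+tN(z))=u(z)+\ell(tN(z))$, so the initial jump is optimal. ∎

## 5. Proof of Theorem C

We first determine $u_c$ up to an error $O(c^{4/3})$. This error is small compared with $c$, which allows us to recover the exact free boundaries.

Put $\varepsilon=c^{1/3}$ and assume that it is small. Constants do not depend on $\varepsilon$. Use coordinates $x=z+tN(z)$ with $z\in\Sigma$ and $t>-t_0$, and write $\tau=t/\varepsilon$. At the remaining points of $\Omega$ set $\tau=-\infty$. The functions $a,\rho,f,N$ are evaluated at $z$. By Lemma 3,
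$$\nabla U=\nabla u(z),\qquad D^2U\,N=0,\qquad N\cdot\nabla t=1,\qquad m_U=ft+O(t^2).$$

**Step 1: inner and outer approximations.** Extend $u|_{\overline\Omega}$ smoothly to a function $\tilde u$, and extend $v$ smoothly. Set
$$V=\tilde u+\varepsilon^2v.$$
The residual $(r-\mathcal L)V-h$ vanishes in $\Omega$, and hence to infinite order on $\Sigma$. It is therefore $O(\varepsilon^4)$ for $\tau\le2\rho$.

By Theorem A,
$$\tilde u-U=-\tfrac16at^3+t^4\cdot(\text{a smooth function}). \tag{5.1}$$
For bounded $\tau$, Taylor's formula and (1.4) give
$$V-U-\varepsilon^2v(z)=\varepsilon^3P(\tau)+\varepsilon^4q(z,\tau)+O(\varepsilon^5),\qquad P(\tau)=\tfrac a6(3\rho^2\tau-\tau^3), \tag{5.2}$$
$$H(\nabla V)=\tfrac a2\,\varepsilon^2(\rho^2-\tau^2)+O(\varepsilon^3). \tag{5.3}$$
Here $q$ is an even polynomial in $\tau$ with smooth coefficients.

Since $w\ge\delta\operatorname{dist}(\cdot,\Sigma)^2$ in $\Omega$, we also have $H(\nabla V)\le-\varepsilon^2$ for $\tau\le-C$. Hence
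$$H(\nabla V)<0\qquad\text{for }\tau\le-\rho-C_1\varepsilon . \tag{5.4}$$

Take Cauchy data on $\Sigma$ with $\varphi=u+\varepsilon^2v+\varepsilon^4q(z,\rho)$. By transversality and the implicit function theorem, these values determine $p$ near $\nabla u$, smoothly in $\varepsilon^2$. Let $E$ be the function given by Lemma 3.

Near $\Sigma$, the function $E$ depends smoothly on $\varepsilon^2$. Its first derivative $\dot E$ in this parameter at $0$ solves $N\cdot\nabla\dot E=0$, so $\dot E=v(z)$. Thus $E-U-\varepsilon^2v(z)-\varepsilon^4q(z,\rho)$ is $O(\varepsilon^4)$ in $C^1$ and vanishes on $\Sigma$. For bounded $\tau$ it follows that
$$V-E=\varepsilon^3P(\tau)+O\big(\varepsilon^4|\tau^2-\rho^2|+\varepsilon^5\big).$$

Since $a\rho^3=3/2$, we have $\tfrac12\mp P(\tau)=\tfrac a6(\tau\mp\rho)^2(2\rho\pm\tau)$. Young's inequality then gives, for $|\tau|\le3\rho/2$,
$$\delta\varepsilon^3(\tau\mp\rho)^2-C_2\varepsilon^5\ \le\ \tfrac c2\mp(V-E)\ \le\ C_2\varepsilon^3(\tau\mp\rho)^2+C_2\varepsilon^5 . \tag{5.5}$$

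Finally, $m_E=O(\varepsilon^2)$ on $\Sigma$. By Lemma 3(c),
$$m_E\ge\delta\varepsilon\qquad\text{for }\tau\ge\rho. \tag{5.6}$$

**Step 2: gluing.** Let $\sigma=C_3\varepsilon^5$ with $C_3$ large, and put $E^\pm=E\pm(c/2-\sigma)$. Define
$$Y=\begin{cases}V,&\tau\le-\tfrac32\rho,\\ \max(V,E^-),&-\tfrac32\rho\le\tau\le-\rho,\\ E^-,&\tau\ge-\rho,\end{cases}\qquad
Z=\begin{cases}V,&\tau\le\rho,\\ \max(V,E^+),&\rho\le\tau\le\tfrac32\rho,\\ E^+,&\tau\ge\tfrac32\rho.\end{cases}$$
By (5.5), on each of the four interfaces the branch used outside the middle strip is strictly the larger one. So $Y$ and $Z$ are Lipschitz, and each is locally a smooth function or a maximum of two.

Where $V\ge E^-$ in the middle strip of $Y$, (5.5) gives $C_2(\tau+\rho)^2\ge(C_3-C_2)\varepsilon^2$. For $C_3$ large, (5.4) applies at such points. Thus $\nabla Y\in K$ a.e., and
$$Y(x)\le Y(y)+\ell(x-y)\qquad\text{for all }x,y. \tag{5.7}$$
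A maximum of subsolutions is a subsolution. So (5.6) and the bound on the residual of $V$ give
$$(r-\mathcal L)Z\le h+C\varepsilon^4 . \tag{5.8}$$

Let $\Pi(\tau)$ equal $0$ for $\tau\le-\rho$, equal $\tfrac12+P(\tau)$ for $|\tau|\le\rho$, and equal $1$ for $\tau\ge\rho$. By Step 1, on all of $\mathbb R^n$,
$$-C\varepsilon^5\le Z-Y\le c+C\varepsilon^5,\qquad Z-Y=c\,\Pi(\tau)+O(\varepsilon^4). \tag{5.9}$$

**Step 3: the value up to $O(\varepsilon^4)$.** *Lower bound.* By (5.7) and (5.9),
$$Z(x)\le Z(y)+\ell(x-y)+c(1+C\varepsilon^2).$$
The function $u$ satisfies the hypotheses of Lemma 2 with zero fixed cost. Taking $\theta=C\varepsilon^2$ and using (5.8), Lemma 2 therefore applies to $(1-\theta)Z+\theta u-C\varepsilon^4$ with fixed cost $c$.

We have $Y-u\le C\varepsilon^2$ on $\overline\Omega$. By (5.7), $Y-u$ does not increase along the exterior rays of $u$. Hence $Z-u\le C\varepsilon^2$ everywhere. It follows that
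$$u_c\ge Z-C\varepsilon^4,\qquad Mu_c\ge c+Y-C\varepsilon^4 .$$

*Upper bound.* Start in $\{\tau\le\rho\}$, and jump from $z+\varepsilon\rho N$ to $z-\varepsilon\rho N$ whenever $\tau=\rho$. The two surfaces are a positive distance apart, so this process is constructed by pasting as in [LZ, Theorem 5].

Since $q$ is even, (5.2) shows that each jump lowers $V$ by its cost $c+\ell(2\varepsilon\rho N)$, up to $O(\varepsilon^5)$. Each jump also lowers $v$ by at least $\delta\varepsilon$. Itô's formula for $v$ bounds the expected discounted number of jumps by $C/\varepsilon$. Itô's formula for $V$ then gives
$$u_c\le V+C\varepsilon^4\qquad\text{on }\{\tau\le\rho\}.$$

If $\tau(x)\le-\rho$, this gives $Mu_c(x)\le c+u_c(x)\le c+Y(x)+C\varepsilon^4$. Otherwise, follow the ray of $E$ backwards from $x$ to a point $y$ with $\tau=-\rho$. By (5.5),
$$Mu_c(x)\le c+E(x)-E(y)+V(y)+C\varepsilon^4\le c+Y(x)+C\varepsilon^4 .$$

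Using also $u_c\le Mu_c$, we obtain $u_c=Z+O(\varepsilon^4)$ on $\mathbb R^n$. This proves part 4. It also gives
$$g:=Mu_c-u_c=c\,(1-\Pi(\tau))+O(\varepsilon^4)\qquad\text{on }\mathbb R^n. \tag{5.10}$$

**Step 4: the target surface.** By (5.10), $g>0$ in $\Omega$. So $(\mathcal L-r)(u_c-V)=0$ there, and interior estimates give
$$|D^k(u_c-V)|\le C\varepsilon^{4-k}\qquad(\tau\le-\rho/2,\ k\le3). \tag{5.11}$$
Write $A_c=D^2u_c$ and $N_c=\nabla H(\nabla u_c)$. For bounded $\tau\le-\rho/2$, (5.1) and (5.11) give
$$N_c=N+O(\varepsilon^2),\qquad A_c=D^2U-at\,\nabla t\otimes\nabla t+O(\varepsilon^2),\qquad A_cN_c=-at\,\nabla t+O(\varepsilon^2). \tag{5.12}$$

The vector $A_cN_c$ is the gradient of $H(\nabla u_c)$. Moreover, $H(\nabla u_c)=H(\nabla V)+O(\varepsilon^3)$ for $\tau\le-\rho/2$. By (5.3) and the implicit function theorem, the zero set of $H(\nabla u_c)$ in this region is a smooth graph $\Sigma_c^-=\{t=\gamma_c(z)\}$, with
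$$\gamma_c=-\varepsilon\rho+O(\varepsilon^2),\qquad\nabla_\Sigma\gamma_c=O(\varepsilon).$$
In this region $H(\nabla u_c)$ is negative inside $\Sigma^-_c$ and positive outside it.

The data $(\Sigma_c^-,u_c,\nabla u_c)$ are $O(\varepsilon)$-close to $(\Sigma,u,\nabla u)$. Let $E_c$ be the function given by Lemma 3. Let $Y_c$ equal $u_c$ on and inside $\Sigma_c^-$, and $E_c$ outside. Then $Y_c$ is $C^1$ and $\nabla Y_c\in K$. We claim that
$$Mu_c=c+Y_c. \tag{5.13}$$

Let $y$ attain the minimum in $Mu_c(x)$. Subadditivity of $\ell$ gives $u_c(y)\le u_c(y')+\ell(y-y')$ for all $y'$. Hence $g(y)=c$, and (5.10) forces $\tau(y)<-\rho/2$. The same inequality then gives $\nabla u_c(y)\in K$. So $y$ lies on or inside $\Sigma_c^-$, and
$$Mu_c(x)=c+Y_c(y)+\ell(x-y)\ge c+Y_c(x).$$
For the reverse inequality, take $y=x$ if $x$ is on or inside $\Sigma_c^-$. Otherwise take the foot $y_c(x)\in\Sigma_c^-$ of the ray of $E_c$ through $x$. This proves (5.13).

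If $x$ is outside $\Sigma_c^-$, any minimiser $y$ differs from $x$ and satisfies $\nabla u_c(y)=\nabla\ell(x-y)\in\partial K$. Thus $y\in\Sigma_c^-$, and $x-y$ is a positive multiple of $N_c(y)$. By Lemma 3(a), $y=y_c(x)$, and $y_c$ is smooth.

**Step 5: an obstacle problem for $g$.** By (1.2), (5.13) and (T2), outside $\Sigma_c^-$ we have
$$g\ge0,\qquad(\mathcal L-r)g=m\,\mathbf 1_{\{g>0\}},\qquad m=m_{E_c}-rc, \tag{5.14}$$
and $m$ is smooth. We now estimate $m$.

The tangent space of $\Sigma_c^-$ is $(A_cN_c)^\perp$. So on $\Sigma_c^-$,
$$D^2E_c=A_c-\frac{A_cN_c\otimes A_cN_c}{N_c\cdot A_cN_c}.$$
By (5.12), the denominator is $-at+O(\varepsilon^2)\ge\delta\varepsilon$, and $D^2E_c=D^2U+O(\varepsilon^2)$. By (5.11), $A_c$ and $N_c$ have bounded derivatives. Since $A_cN_c=O(\varepsilon)$, the displayed matrix is uniformly Lipschitz along $\Sigma_c^-$.

Hence $m=m_U+O(\varepsilon^2)=ft+O(\varepsilon^2)$ on $\Sigma_c^-$. Along the rays of $E_c$, while $\tau$ stays bounded, $m$ increases at rate $f+O(\varepsilon)$ and $t$ increases at rate $1+O(\varepsilon)$. Lemma 3 now gives, outside $\Sigma_c^-$,
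$$m=ft+O(\varepsilon^2),\quad|\nabla m|\le C\quad(\tau\le2\rho),\qquad m\ge\delta\operatorname{dist}(\cdot,\Omega)\quad(\tau\ge\rho/2). \tag{5.15}$$

**Step 6: locating the trigger surface.** By (5.10), $g>0$ for $\tau\le\rho-C\varepsilon^{1/2}$, and $g\le C\varepsilon^4$ for $\tau\ge\rho$.

Suppose that $g(x_1)>0$ and $\overline{B_R(x_1)}\subset\{\tau\ge\rho\}$, with $R\le1$. Recall that $b$ grows at most linearly. By (5.14) and (5.15), there is a fixed $\eta>0$ such that
$$\mathcal L\big(g-\eta\varepsilon|x-x_1|^2\big)>0\quad\text{on }\{g>0\}\cap B_R(x_1).$$
The function in parentheses has a positive maximum over the closed ball, and this maximum must lie on the sphere. So $\eta\varepsilon R^2\le C\varepsilon^4$, that is, $R\le C\varepsilon^{3/2}$.

Consequently $g=0$ for $\tau\ge\rho+C\varepsilon^{1/2}$, and
$$\partial\{g>0\}\subset\{|\tau-\rho|\le C\varepsilon^{1/2}\}. \tag{5.16}$$

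**Step 7: smoothness of the trigger surface.** We use the directional monotonicity argument for obstacle problems (see [PSU, Ch. 4]). Fix $z\in\Sigma$. On a small fixed ball about $0$, put
$$g_\varepsilon(\xi)=\varepsilon^{-3}g(z+\varepsilon\rho N+\varepsilon\xi),\qquad\mathcal L_\varepsilon=\Delta_\xi+\varepsilon b\cdot\nabla_\xi .$$
By (5.10), (5.14), (5.15) and $W^{2,p}$ estimates, $g_\varepsilon$ converges in $C^1$, uniformly in $z$, to
$$g_0(\xi)=\tfrac a6\lambda^2(3\rho-\lambda),\qquad\lambda=(-\nabla t(z)\cdot\xi)_+ .$$
On $\{g_\varepsilon>0\}$, (5.14) and (5.15) give $\mathcal L_\varepsilon g_\varepsilon\ge k_0>0$ and $|\mathcal L_\varepsilon\partial_eg_\varepsilon|\le C_4$ for all unit vectors $e$.

Put $\theta=k_0/(2C_4)$. Let $e$ range over the unit vectors in a fixed narrow cone about $-N(z)$. From the formula for $g_0$, there is a fixed $R>0$ such that $\theta\partial_eg_0\ge g_0$ on $B_{2R}$. We claim that $\theta\partial_eg_\varepsilon\ge g_\varepsilon$ on $B_R$ for small $\varepsilon$.

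Suppose this fails at $\xi_1\in B_R$. Then
$$\Psi=\theta\partial_eg_\varepsilon-g_\varepsilon+\frac{k_0}{8n}|\xi-\xi_1|^2$$
has a negative minimum over $\overline{B_R(\xi_1)}$. Where $g_\varepsilon=0$ we have $\nabla g_\varepsilon=0$, so $\Psi\ge0$. Where $g_\varepsilon>0$ we have $\mathcal L_\varepsilon\Psi<0$. The minimum therefore lies on the sphere. But there $\Psi\ge k_0R^2/(8n)-o(1)>0$, a contradiction.

So $g$ is monotone in a cone of directions about $N(z)$. Together with (5.16), this shows that $\{g>0\}=\{t<\beta_c(z)\}$, where $\beta_c$ is Lipschitz and $\beta_c=\varepsilon\rho+O(\varepsilon^{3/2})$.

Near this boundary, $\Delta g=(m-b\cdot\nabla g+rg)\mathbf 1_{\{g>0\}}$. The factor in parentheses is Hölder continuous, and it equals $m>0$ on the boundary. By (T2), the boundary is $C^{1,\alpha}$. Since $\nabla g$ vanishes there, boundary Schauder estimates show inductively that $\nabla g$ is $C^{k,\alpha}$ up to the boundary whenever the boundary is $C^{k,\alpha}$. Then (T2) improves the boundary to $C^{k+1,\alpha}$.

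Thus $\Sigma_c^+$ is smooth, and $u_c$ is smooth up to it from inside. The cone condition makes $\Sigma_c^+$ transversal to $N$, so $\beta_c$ is smooth. This proves part 1.

The rays of $E_c$ have direction $N+O(\varepsilon)$ near $\Sigma_c^+$. Each therefore crosses $\Sigma_c^+$ transversally and outwards, and hence exactly once. With Step 4, this proves part 2.

Finally, $\Sigma_c^+$ and $\Sigma_c^-$ are a positive distance apart, so the strategy in part 3 is well defined by pasting. After a possible initial jump it stays in the compact closure of the waiting region. There $(r-\mathcal L)u_c=h$, and each jump lowers $u_c$ by exactly its cost. Itô's formula shows that the expected cost of this strategy is $u_c$. ∎
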